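\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathcal C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\wt}{\operatorname{wt}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Rateless Polar Codes with Near-Optimal Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The overhead of a rateless code is the mutual information that a receiver must collect beyond the $K$ information bits. For any class of binary-input symmetric channels ordered by degradation, we construct a linear rateless code with $O(n\log n)$ decoding, error probability $2^{-E}$ and overhead $K^{\alpha}\sqrt{KE}$, where $\alpha>0$ is arbitrarily small. The guarantee holds simultaneously for all channels in the class of capacity at least $K^{-\alpha/6}$. Up to the factor $K^\alpha$, no code can do better, even one designed for a known channel. Without any ordering, we obtain overhead $K^{4/5+\alpha}E^{2/5}$ with one code for all such binary-input symmetric channels. Both results use a single kernel that polarizes every symmetric channel at a nearly optimal speed.
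\end{abstract}

\section{Introduction}

A transmitter often has to start sending before it knows how good its channel is. A {\em rateless code} allows this. The transmitter sends the bits of one long codeword in order, and each receiver listens until it is able to decode.

A receiver that has seen $n$ outputs of a channel $W$ has collected $nI(W)$ bits of mutual information. The amount by which this must exceed the number $K$ of information bits is the {\em overhead}. A scheme achieves capacity if its overhead is $o(K)$, and it has scaling exponent $\mu$ if its overhead is $O(K^{1-1/\mu})$. Even when the channel is known, error probability $2^{-E}$ generally costs an overhead of order $\sqrt{KE}$. We ask whether an efficient rateless code can approach this at all stopping times at once.

Efficient rateless codes are known for erasure channels \cite{Luby,Sho}, Gaussian channels \cite{ETW} and binary symmetric channels \cite{ADE}. For erasures, LT codes already have overhead $\sqrt K$ up to logarithmic factors. Li, Tse, Chen and Shen \cite{LTCS} used polar codes \cite{Arikan} to achieve capacity on any class of binary-input memoryless symmetric (BMS) channels ordered by degradation. Their method, {\em incremental freezing}, comes with no bound on the overhead beyond $o(K)$. Related schemes appear in \cite{HHM,Huang}. Mondelli et al.\ \cite{Mondelli} removed the ordering for a finite family of $Q$ channels. Their scaling exponent is bounded by $\mu+Q-1$, where $\mu$ is that of ordinary polar codes. The recent design of Zhang et al.\ \cite{Zhang} allows arbitrary lengths and is assessed by simulation. For one {\em known} channel, large kernels bring the scaling exponent down to nearly $2$ \cite{FHMV,GRY,WD}. Beyond the erasure channel, those kernels are chosen for the channel at hand.

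In this paper we show that being rateless costs at most a factor $K^\alpha$ in overhead. For every ordered class, one code has overhead $K^\alpha\sqrt{KE}$ at every stopping time (Theorem~\ref{thm:main}). To our knowledge this is new even for binary symmetric or binary-input AWGN channels. For the unordered class of all BMS channels we obtain scaling exponent arbitrarily close to $5$ (Theorem~\ref{thm:all}). We do not reach the optimal exponent in that case.

Putting better polar codes into incremental freezing is not enough. With transmissions of length $L$, the receiver may waste $L$ symbols in an unfinished transmission, and each finished one has about $\sqrt L$ unpolarized bits. The total $L+K/\sqrt L$ is at least of order $K^{2/3}$. So recent symbols should be decoded in short blocks and older ones in long blocks. But a bit that is sent to help a short block is wasted once that block becomes part of a long one.

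Our remedy is {\em temporary freezing}. The helping bit is sent as its sum with a second bit, which the receiver can decode now but will lose if the channel turns out to be worse. An early receiver uses the sum to learn the helping bit. A late receiver decodes the helping bit from the long block, and uses the sum to learn the second bit. Both make use of it. The device is akin to the chaining of polar blocks in \cite{HU}. We use it inside a cascade of syndromes, a structure familiar from erasure codes \cite{LMSS} and feedback schemes \cite{OW}.

Section~\ref{sec:codes} gives the constructions and their proofs. Section~\ref{sec:finite} compares them with the fundamental limits, and Section~\ref{sec:con} concludes.

\section{Rateless Polar Codes}
\label{sec:codes}

\subsection{Polar Codes Basics}

Logarithms are to base $2$. A BMS channel $W$ is equivalent to a binary symmetric channel whose crossover probability $P\in[0,1/2]$ is random and revealed to the receiver. With $h_2$ the binary entropy function, put
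\begin{gather*}
H(W)=1-I(W)=\Ex\,h_2(P),\\
Z(W)=\Ex\,2\sqrt{P(1-P)},\qquad V(W)=\Ex(1-2P).
\end{gather*}
Then $H\le Z$ and $I\le V$. Also $Z\le 1-\frac12\Ex(1-2P)^2\le 1-I/2$.

A {\em kernel} is an invertible $\ell\times\ell$ binary matrix $M$. The transform $U^B$ of a block $B$ of $L=\ell^j$ bits is indexed by strings $s\in\{1,\dots,\ell\}^j$ in lexicographic order. A single bit is its own transform. If $B$ consists of consecutive sub-blocks $B_1,\dots,B_\ell$, then
\[
U^B_{si}=\sum_{k=1}^{\ell}M_{ik}\,U^{B_k}_s .
\]
Let a uniformly random block be sent over $W$, and let $W^s$ be the channel from $U_s^B$ to the outputs and the earlier transform bits. We use the following standard facts \cite{Arikan,GRY}. Each $W^s$ is BMS, $W^{si}=(W^s)^i$, and $\sum_s H(W^s)=LH(W)$. The successive cancellation decoder visits the indices in order, using $O(L\log L)$ operations. At each index it is either told the bit or decides it. By symmetry, for {\em every} transmitted block, the decision at $s$ made from correct earlier bits is wrong with probability at most $H(W^s)$.

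\subsection{Ordered Classes and the Nesting Property}

Write $W\succeq W'$ if $W$ is {\em less noisy} than $W'$, that is, if $I(Q;Y)\ge I(Q;Y')$ for every Markov chain $Q-X-(Y,Y')$, where $Y,Y'$ are the outputs of $W,W'$ on input $X$. This holds whenever $W'$ is degraded with respect to $W$. It implies the nesting property
\begin{equation}\label{eq:nest}
H(W^s)\le H(W'^s)\qquad\text{for all }s
\end{equation}
(see \cite{SW}). Indeed, replace the outputs of $W$ by those of $W'$ one at a time. At each replacement, apply the definition with $Q=U_s$, conditionally on the earlier transform bits and the other outputs.

An {\em ordered class} is a family of BMS channels $W(c)$, $0\le c\le1$, with $I(W(c))=c$ and $W(c)\succeq W(c')$ for $c\ge c'$. A finite chain of distinct capacities, or a class with a peak rate below $1$ as in \cite{LTCS}, extends to such a family. One adds the noiseless and useless channels, and fills each gap with mixtures of the two channels at its ends.

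\subsection{One Kernel for All Channels}

All channels of the class must be polarized by the same transform. Whether one kernel can polarize all BMS channels at nearly optimal speed was left open in \cite[Section 2.4]{GRY}. We show that it can. The proof uses weight spectra in the manner of Shulman and Feder \cite{SF}, on both the codes and their duals as in \cite{WD}. Put
\[
m(W)=\min\{Z(W),V(W)\},\qquad g(W)=\Big(\log\frac{2}{m(W)}\Big)^{-1/2}\le 1,
\]
with $g(W)=0$ if $m(W)=0$.

\begin{lemma}\label{lem:kernel}
There is an absolute constant $C$ such that, for every $\ell\ge4$, some $\ell\times\ell$ kernel satisfies
\[
\sum_{i=1}^\ell g(W^i)\le C\sqrt\ell\,(\log\ell)^{3/2}\,g(W)\qquad\text{for every BMS channel }W.
\]
\end{lemma}

\begin{proof}
In this proof $c,C>0$ are absolute constants that may change from line to line. Let $A_i$ be the span of the first $i$ rows of $M$. Choose $M$ so that for all $0\le i\le\ell$ and $1\le w\le\ell$,
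\begin{equation}\label{eq:spec}
\begin{aligned}
\#\{x\in A_i^\perp:\wt x=w\}&\le \ell^3\tbinom{\ell}{w}2^{-i},\\
\#\{a\in A_i:\wt a=w\}&\le \ell^3\tbinom{\ell}{w}2^{i-\ell}.
\end{aligned}
\end{equation}
For a uniformly random invertible $M$, each of these $2\ell(\ell+1)<\ell^3$ conditions fails with probability at most $\ell^{-3}$, by Markov's inequality. So $M$ exists.

Fix $W$ and write $H=H(W)$. Let $\nu\in\F_2^\ell$ be the noise in $\ell$ uses of $W$, and let $\pi$ be its law given the crossover probabilities $P_1,\dots,P_\ell$. Decoding on $W^i$ amounts to guessing $(M\nu)_i$ from the $P_k$ and $(M\nu)_{<i}$. For $u\in\F_2^{i-1}$, let $\pi_0(u)$ and $\pi_1(u)$ be the $\pi$-probabilities that $(M\nu)_{<i}=u$ and that $(M\nu)_i$ is $0$ or $1$, respectively. Then
\begin{equation}\label{eq:ZV}
Z(W^i)=2\,\Ex\sum_u\sqrt{\pi_0(u)\pi_1(u)},\qquad V(W^i)=\Ex\sum_u|\pi_0(u)-\pi_1(u)|.
\end{equation}
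For a real function $f$ on $\F_2^\ell$, put $\hat f(a)=\sum_e f(e)(-1)^{a\cdot e}$. The Cauchy--Schwarz inequality and Parseval's identity on $\F_2^{i-1}$ give
\begin{equation}\label{eq:pars}
\sum_u\Big|\sum_{e:\,(Me)_{<i}=u}(-1)^{(Me)_i}f(e)\Big|\le\Big(\sum_{a\in A_i\setminus A_{i-1}}\hat f(a)^2\Big)^{1/2}.
\end{equation}

{\em Case 1: $m(W)\ge\ell^{-4}$.} The variable $R=-\log\pi(\nu)$ is a sum of $\ell$ i.i.d.\ nonnegative terms $R_k$ of mean $H$. They satisfy $\Ex 2^{R_k/2}=\Ex(\sqrt P+\sqrt{1-P})\le\sqrt2$. By Bernstein's inequality,
\[
\Pr(|R-\ell H|\ge t)\le 2\exp(-ct^2/\ell)\qquad(0\le t\le \ell).
\]

Suppose that $i-1=\ell H+2t$ with $t>0$, and put $\gamma=\ell H+t$. Guess $\nu$ to be the unique $e$ with $(Me)_{<i}=(M\nu)_{<i}$ and $\pi(e)\ge2^{-\gamma}$. This fails with probability at most
\[
\Pr(R>\gamma)+\sum_{0\ne x\in A_{i-1}^\perp}\Pr\big(\pi(\nu+x)\ge2^{-\gamma}\big).
\]
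The summand depends only on $\wt x$, and its sum over all $x\in\F_2^\ell$ is at most $2^\gamma$. By (\ref{eq:spec}), the sum displayed is at most $\ell^32^{\gamma-i+1}=\ell^32^{-t}$. Since $Z(W^i)$ is at most twice the square root of the error probability,
\[
Z(W^i)\le 2\big(2\exp(-ct^2/\ell)+\ell^32^{-t}\big)^{1/2}.
\]

Suppose instead that $i=\ell H-2t$ with $t>0$, and put $\gamma=\ell H-t$. Let $f(e)=\pi(e)$ if $\pi(e)\le2^{-\gamma}$, and $f(e)=0$ otherwise. The expected mass removed is $\Pr(R<\gamma)$. Moreover $\Ex\hat f(a)^2$ depends only on $\wt a$, and $\sum_a\hat f(a)^2=2^\ell\sum_ef(e)^2\le2^{\ell-\gamma}$. So (\ref{eq:spec})--(\ref{eq:pars}) and Jensen's inequality give
\[
V(W^i)\le 2\exp(-ct^2/\ell)+(\ell^32^{-t})^{1/2}.
\]

Together these bounds give $m(W^i)\le C\ell^{3/2}\exp(-c(i-\ell H)^2/\ell)$ for all $i$. Hence $g(W^i)\le C\sqrt\ell/|i-\ell H|$ once $|i-\ell H|\ge C\sqrt{\ell\log\ell}$. Using $g\le1$ for the other indices, we get $\sum_ig(W^i)\le C\sqrt\ell\log\ell$. This suffices, because $g(W)\ge(1+4\log\ell)^{-1/2}$.

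{\em Case 2: $m=m(W)<\ell^{-4}$.} In the first formula of (\ref{eq:ZV}), use subadditivity of the square root and the identity $\Ex\sum_e\sqrt{\pi(e)\pi(e+x)}=Z(W)^{\wt x}$. In the second, use (\ref{eq:pars}) with $f=\pi$ and the identity $\Ex|\hat\pi(a)|=V(W)^{\wt a}$. This yields
\[
Z(W^i)\le\sum_{0\ne x\in A_{i-1}^\perp}Z(W)^{\wt x},\qquad V(W^i)\le\sum_{0\ne a\in A_i}V(W)^{\wt a}.
\]
If $m=0$, then all $m(W^i)$ vanish, so let $m>0$. By (\ref{eq:spec}), a nonzero word of weight $w$ in $A_{i-1}^\perp$ forces $2^{i-1}\le\ell^{w+3}$, so $w\ge i/(5\log\ell)$. Likewise, nonzero words of $A_i$ have weight at least $(\ell+1-i)/(5\log\ell)$. Take the inequality for whichever of $Z(W),V(W)$ equals $m$, and let $d_i$ be the minimum weight of the code in it. Then
\[
m(W^i)\le\sum_{w\ge d_i}(\ell m)^w\le 2(\ell m)^{d_i}\le m^{d_i/2}.
\]
Thus $g(W^i)\le2g(W)/\sqrt{d_i}$, and summing gives $C\sqrt{\ell\log\ell}\,g(W)$.
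\end{proof}

We now fix parameters for the rest of the paper. Given $\alpha>0$, put $\epsilon=\alpha/6$. Choose $\ell$ so that $C(\log\ell)^{3/2}\le\ell^{\epsilon/2}$, and use the kernel of Lemma~\ref{lem:kernel}. Let $K$ be large in terms of $\alpha$, let $E\ge1$, and put
\[
\delta=2^{-E}K^{-3},\qquad \omega=K^\epsilon\sqrt E,\qquad \kappa=K^{-\epsilon}/2 .
\]
All implied constants depend only on $\alpha$.

Consider a transform of length $L\le2K$. An index $s$ is {\em good} for $W$ if $H(W^s)\le\delta$, and {\em weak} otherwise. It is {\em bad} if $I(W^{s'})\le\delta$ for some prefix $s'$ of $s$, possibly $s$ itself. A bad index has $I(W^s)\le L\delta<1/2$, so it is weak. A weak index that is not bad is {\em soft}. Every extension of a bad index is bad. By (\ref{eq:nest}), the weak set and the bad set both grow as the channel gets noisier. For every BMS channel $W$,
\begin{equation}\label{eq:count}
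\#\{\text{soft indices}\}\le\omega\sqrt L,\qquad \#\{\text{weak indices}\}\le LH(W)+\omega\sqrt L .
\end{equation}
To see this, iterate Lemma~\ref{lem:kernel} to get $\sum_sg(W^s)\le L^{(1+\epsilon)/2}$. So at most $L^{(1+\epsilon)/2}\sqrt{\log(2/\delta)}\le\frac12\omega\sqrt L$ indices have $m(W^s)>\delta$, and these include the soft ones. Every other weak index has $H(W^s)\ge1-\delta$. There are at most $LH(W)/(1-\delta)\le LH(W)+\frac12$ of those.

\subsection{A Rateless Scheme: Basic Version}

We assume that the receiver knows its channel. Operation counts treat arithmetic on likelihoods as unit cost and take the tables of indices as precomputed.

\begin{theorem}\label{thm:main}
For every $\alpha>0$ there is $K_0$ with the following property. Let $\C$ be an ordered class, let $K\ge K_0$ and $E\ge1$, and suppose that
\[
\Gamma=K^\alpha\sqrt{KE}
\]
is at most $K$. Then there is a binary linear code with $K$ information bits and length $N=O(K^{1+\alpha/6})$ such that, for every $W\in\C$ with $I(W)\ge K^{-\alpha/6}$ and every $n$ with
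\[
nI(W)\ge K+\Gamma,
\]
every message is decoded from the first $\min(n,N)$ outputs of $W$ with error probability at most $2^{-E}$. Encoding takes $O(N\log N)$ operations and decoding takes $O(n\log n)$.
\end{theorem}

The bound on $I(W)$ admits any fixed channel of positive capacity once $K$ is large.

The scheme sends the message uncoded, then a syndrome of the message, then a syndrome of that syndrome, and so on. When $H(W)=h$, these layers need about $K,hK,h^2K,\dots$ bits, which add up to $K/I(W)$. Since $h$ is unknown, all layers have to grow together. We first say what this requires of a syndrome.

Cut strings into {\em rows} of $\Delta$ bits, and put $T=\lceil2K/(\kappa\Delta)\rceil$. Transmission proceeds in {\em steps} $\tau=0,1,\dots,\tau_*$, where $\tau_*=\lfloor(1-\kappa)T\rfloor$. Step $\tau$ is aimed at entropy $h_\tau=\tau/T\le 1-\kappa$. A {\em schedule} is a sequence of positive integers $r(\tau)\le2K/\Delta$ with $r(\tau+1)-r(\tau)\in\{0,1\}$.

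A {\em running syndrome with excess $b$} for a class $\C$ assigns to each schedule a linear map $\sigma$, defined on strings $x$ of $r(\tau_*)$ rows, with the following property. For every $x$, every $\tau$, and every $W\in\C$ with $H(W)\le h_\tau$, a decoder recovers the first $r(\tau)-1$ rows of $x$, with error probability at most $r(\tau)\Delta\delta$, from
\begin{itemize}
\item the outputs of $W$ on the first $r(\tau)$ rows of $x$, and
\item the first $\lfloor h_\tau r(\tau)\Delta+b\rfloor$ bits of $\sigma(x)$.
\end{itemize}
The string $\sigma(x)$ is padded with zeros as needed.

\begin{lemma}\label{lem:cascade}
Let $\C$ be any class of BMS channels that has a running syndrome with excess $b$, where $\max(\Delta,\omega^2)\le b\le K^{1-2\epsilon}$. Then there is a linear code with the length and the error guarantee of Theorem~\ref{thm:main}, with $bK^{3\epsilon}$ in place of $\Gamma$.
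\end{lemma}

\begin{proof}
Define
\[
r_0(\tau)=\lceil K/\Delta\rceil+1,\qquad r_{k+1}(\tau)=\lceil h_\tau r_k(\tau)+b/\Delta\rceil+1 .
\]
Then $r_{k+1}(\tau)\Delta\le h_\tau r_k(\tau)\Delta+3b$, and so
\begin{equation}\label{eq:layer}
r_k(\tau)\Delta\le h_\tau^k(K+2b)+3b/\kappa\le2K .
\end{equation}
Each $r_k$ is a schedule, by induction on $k$: in one step $h_\tau r_k(\tau)$ increases by at least $0$ and at most $h_{\tau+1}+r_k(\tau)/T\le(1-\kappa)+\kappa=1$.

Let layer $x_0$ be the message, padded with zeros. Let layer $x_{k+1}$ be the syndrome of $x_k$ for the schedule $r_k$, taken to length $r_{k+1}(\tau_*)\Delta$. Stop at $k_*=\lceil\kappa^{-1}\ln K\rceil$. By (\ref{eq:layer}), the last layer $x_{k_*}$ has at most $4b/\kappa$ bits.

The last layer is sent first, with heavy protection. Let $L_*$ be the least power of $\ell$ that is at least $16b/\kappa$. Then $16\omega^2\le L_*\le2K$. The binary symmetric channel with crossover probability $0.1$ has capacity above $1/2$, so by (\ref{eq:count}) it has at least $L_*/4$ good indices. Put $x_{k_*}$ on these, set the other transform bits to zero, invert the transform, and repeat each resulting bit $\lceil4/\kappa\rceil$ times. If $I(W)\ge\kappa$, the repeated channel has $Z\le(1-\kappa/2)^{4/\kappa}\le\exp(-2)$. Hard decisions, with random tie-breaking, then give a crossover probability below $0.1$. So $x_{k_*}$ is decoded with error probability at most $L_*\delta$.

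After this, step $\tau$ sends, uncoded, the rows that bring each layer $k<k_*$ up to $r_k(\tau)$ rows. By (\ref{eq:layer}), the number of bits sent through step $\tau$ is
\[
n_\tau\le \frac{K}{1-h_\tau}+O(b\kappa^{-2}\log K).
\]
In particular $N=n_{\tau_*}=O(K^{1+\epsilon})$.

Now let $W\in\C$ have $I(W)\ge2\kappa$, and take $\tau=\lceil TH(W)\rceil$. Then $\tau\le\tau_*$, since $1/T\le\kappa$. Also $I(W)\le1-h_\tau+1/T$, so
\[
n_\tau I(W)\le K+\frac K{\kappa T}+O(b\kappa^{-2}\log K)\le K+bK^{3\epsilon}.
\]
A receiver with $nI(W)\ge K+bK^{3\epsilon}$ has therefore heard step $\tau$. It decodes $x_{k_*}$ and works backward. The first $r_{k+1}(\tau)-1$ rows of $x_{k+1}$ contain enough syndrome bits to recover the first $r_k(\tau)-1$ rows of $x_k$. For $k=0$ these rows contain the message. The total error probability is at most $N\delta\le2^{-E}$.
\end{proof}

The cost of this code is the sum of the costs of its layers. It remains to find a running syndrome with small excess.

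\subsection{An Example}

For illustration take $\ell=2$ and the kernel $(v_1,v_2)\mapsto(v_1+v_2,v_2)$. Let $B_1,B_2$ be consecutive blocks, and let $v_1,v_2$ be their transform bits at an index that stays soft over many steps. A receiver that stops after $B_1$ has to be told $v_1$. A receiver that hears both blocks polarizes further, and may need only $v_1+v_2$. For that receiver, sending $v_1$ would be a waste.

Let $\eta$ be a transform bit of an earlier block that is good until $B_2$ arrives and turns weak soon afterward. We put $v_1+\eta$ in the syndrome. The early receiver decodes $\eta$ from the channel and obtains $v_1$. The late receiver decodes $B_1B_2$ first and obtains $\eta$, which would otherwise have had to be sent. We call $\eta$ the {\em mask} of $v_1$.

\subsection{Temporary Freezing}

We now do this at all scales. Each scale draws its masks from a separate supply, which keeps the decoding order free of cycles.

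\begin{lemma}\label{lem:mask}
Under the hypotheses of Theorem~\ref{thm:main}, let $\Delta$ be the least power of $\ell$ that is at least $\omega\sqrt K$. Then $\C$ has a running syndrome with excess $b=K^{2\epsilon}\omega\sqrt K$. Computing it, or decoding it, on $L$ bits takes $O(L\log L)$ operations.
\end{lemma}

\begin{proof}
Fix a schedule $r$. Good, weak, bad and soft {\em at step $\tau$} refer to the channel $W(1-h_\tau)$. At step $0$ every index is good. A row is {\em received} at step $\tau$ if it is among the first $r(\tau)$ rows.

{\em Headers and blocks.} Let $J$ be the least integer with $\Delta\ell^J>2K$, and put $q=\lceil2T\omega/\sqrt\Delta\rceil$. The first $Jq$ rows form $J$ {\em headers} of $q$ rows each, numbered $0,\dots,J-1$. Each header row is transformed separately.

The remaining rows form the {\em body}. For each $j$, partition the body into consecutive {\em level-$j$ blocks} of $\ell^j$ rows. Each block has $\ell$ {\em children} if $j\ge1$, and has a {\em parent} at level $j+1$. Let $\beta(B)$ be the first step at which $B$ is completely received, and let $\beta^+(B)$ be that step for its parent. Either may be $\infty$. Call $B$ {\em active} at step $\tau$ if $\beta(B)\le\tau<\beta^+(B)$. The active blocks partition the received part of the body. They have levels below $J$, and there are fewer than $\ell$ of them at each level.

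Let $\mathcal S(B)$ be the set of indices of $B$ that are soft at step $\beta^+(B)$, and let it be empty if $\beta^+(B)=\infty$. Put
\[
\mathcal F_\tau(B)=\{\text{indices of $B$ that are weak at step $\tau$}\}\setminus\mathcal S(B).
\]
The bits in $\mathcal S(B)$ will be frozen temporarily, and those in $\mathcal F_\tau(B)$ permanently.

{\em Masks.} List the $q\Delta$ transform bits of header $j$ as $\eta_{j,1},\eta_{j,2},\dots$ in the order in which they become weak, with those that never do placed last. Put $\eta_{j,p}=0$ for $p>q\Delta$, and regard these as always good. We call $p$ the {\em rank}. By (\ref{eq:count}), the bits that are weak at step $\tau$ have rank at most
\[
p_\tau=\lfloor q(\Delta h_\tau+\omega\sqrt\Delta)\rfloor .
\]

Consider a level-$(j+1)$ block that is completed at step $t\ge1$. By (\ref{eq:count}), its children $B$ have altogether at most $w_j=\lfloor\ell\omega\sqrt{\Delta\ell^j}\rfloor$ bits $U^B_s$ with $s\in\mathcal S(B)$. Give these bits distinct masks $\eta_{j,p}$ with
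\begin{equation}\label{eq:rank}
p_t<p\le p_t+w_j .
\end{equation}
These masks are good up to and including step $t$. Blocks completed at step $0$ need no masks for their children.

No mask is assigned twice. The schedule adds at most one row per step, so the next level-$(j+1)$ block is completed at a step $t'\ge t+\ell^{j+1}$, and
\[
p_{t'}-p_t\ge q\Delta\ell^{j+1}/T-1\ge2\omega\sqrt\Delta\,\ell^{j+1}-1\ge w_j .
\]

{\em The syndrome.} If $B$ has level at least $1$, call its index $si$ {\em inherited} if $s$ is bad at step $\beta(B)$. At step $\tau$ we append the following bits to the syndrome.
\begin{itemize}
\item[(a)] Each weak transform bit of a received header row, unless it was sent earlier or used earlier as a mask in (b).
\item[(b)] For each $B$ with $\beta(B)=\tau$ and each $s\in\mathcal S(B)$, the sum of $U^B_s$ and its mask.
\item[(c)] For each $B$ with $\beta(B)\le\tau\le\beta^+(B)$, each $U^B_s$ with $s\in\mathcal F_\tau(B)$, unless $s$ is inherited or this bit was sent earlier.
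\end{itemize}

We claim that, for $\beta(B)\le\tau\le\beta^+(B)$, the bits of type (c) sent through step $\tau$ for $B$ and its sub-blocks number exactly $|\mathcal F_\tau(B)|$, and that they determine $U^B_s$ for all $s\in\mathcal F_\tau(B)$.

Argue by induction on the level. For each child $B'$, the set $\mathcal F_{\beta(B)}(B')$ is exactly the set of indices that are bad at step $\beta(B)$, and $B'$ sends nothing after that step. So the bits sent for the children determine, through the kernel, the inherited bits of $B$, and are equal to them in number. Inherited indices are bad from step $\beta(B)$ on, so they lie in $\mathcal F_\tau(B)$. Finally, $\mathcal F_\tau(B)$ grows with $\tau$, and rule (c) supplies each of its other elements once. This proves the claim.

{\em Length.} Count the bits sent through step $\tau$. By the claim and (\ref{eq:count}), those of type (c) number at most
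\[
\sum_{B\text{ active}}\big(h_\tau|B|+\omega\sqrt{|B|}\big).
\]
Each bit of type (a) or (b) involves one header bit $\eta_{j,p}$. No header bit is involved twice, because a mask is still good when it is used.

If header $j$ is not completely received, it occurs only in (a), and at most $\Delta h_\tau+\omega\sqrt\Delta$ times per received row. If it is completely received, at most $p_\tau$ of the ranks involved are $p_\tau$ or less. Larger ranks occur only in (b). By (\ref{eq:rank}), all the parents completed by step $\tau$ account for at most $w_j$ of them. At most one incomplete parent has a completed child, and it accounts for at most $w_j$ more.

So the syndrome length exceeds $h_\tau r(\tau)\Delta$ by at most
\[
J\big(q\omega\sqrt\Delta+3\ell\omega\sqrt{2K}\big).
\]
Here $J=O(\log K)$ and $q\omega\sqrt\Delta\le2T\omega^2+\omega\sqrt\Delta=O(\omega\sqrt K/\kappa)$. The excess is therefore $O(K^\epsilon\omega\sqrt K\log K)$, which is at most $b$.

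{\em Decoding at step $\tau$.} For $j=J-1,J-2,\dots,0$, first decode the received rows of header $j$, and then the active blocks of level $j$. We check that every weak bit is known when it is needed.

A weak bit $\eta_{j,p}$ of the header was either sent in (a) or used in (b). In the second case, let $t$ be the step in (\ref{eq:rank}). Then $p_t<p\le p_\tau$, so $t<\tau$. The bit that it masks thus lies in a completed block of level $j+1$. That block is contained in an active block of level above $j$, which has already been decoded. So the sum in (b) reveals $\eta_{j,p}$.

Once header $j$ is decoded, the masks can be removed from the bits $U_s^B$, $s\in\mathcal S(B)$, of each active level-$j$ block $B$. The other weak indices of $B$ lie in $\mathcal F_\tau(B)$, and their bits are known by the claim.

Successive cancellation therefore makes decisions only at indices that are good at step $\tau$. By (\ref{eq:nest}), these are good for every $W\in\C$ with $H(W)\le h_\tau$. There are at most $r(\tau)\Delta$ decisions, so all $r(\tau)$ rows are recovered with error probability at most $r(\tau)\Delta\delta$. Apart from successive cancellation, the encoder and decoder only apply the kernel and its inverse at logarithmically many levels. This gives the stated cost.
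\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Lemma~\ref{lem:mask} we have $bK^{3\epsilon}=K^{6\epsilon}\sqrt{KE}=\Gamma\le K$. Hence $b\le K^{1-3\epsilon}$ and $\omega\le\sqrt K$, so $\max(\Delta,\omega^2)\le b$. Apply Lemma~\ref{lem:cascade}. The layers have total length at most $N$ at the encoder and at most $n$ at the decoder, which gives the operation counts.
\end{proof}

\subsection{Extension to Unordered Channels}

Masks rely on nesting. The count (\ref{eq:count}) and Lemma~\ref{lem:cascade} do not. We combine them with the staircase and Reed--Solomon checks of Hassani and Urbanke \cite{HU}, which need to know only how many indices are weak.

\begin{theorem}\label{thm:all}
Theorem~\ref{thm:main} holds with $\C$ the class of all BMS channels and
\[
\Gamma=K^{4/5+\alpha}E^{2/5}\le K,
\]
except that encoding takes $N(\log N)^{O(1)}$ operations and decoding takes $n(\log n)^{O(1)}$.
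\end{theorem}

\begin{proof}
Let $L$ be the least power of $\ell$ that is at least $(K\omega)^{2/5}$. Put $v=\lceil\log(L+1)\rceil$, $\Delta=vL^2$ and $b=K^\epsilon(K\omega)^{4/5}$. Then $bK^{3\epsilon}\le\Gamma\le K$. In particular $\omega\le K^{1/4}$, and $\max(\Delta,\omega^2)\le b\le K^{1-2\epsilon}$. By Lemma~\ref{lem:cascade}, it suffices to give a running syndrome with excess $b$.

Cut $x$ into {\em groups}, each made of $v$ blocks of length $L$, so that a row has $L$ groups. Transform each block, and number the indices $s=1,\dots,L$ in decoding order. The $v$ bits with index $s$ in group $i$ form a symbol $u_{i,s}\in\F_{2^v}$. Put $u_{i,s}=0$ for $i\le0$, and fix distinct nonzero $z_1,\dots,z_L\in\F_{2^v}$. Through step $\tau$, the syndrome consists of the checks
\[
\sum_{s=1}^L z_s^{\,e}\,u_{t+1-s,\,s},\qquad 1\le t\le r(\tau)L,\quad 0\le e<Lh_\tau+\omega\sqrt L .
\]
Each step appends the checks that are new. The number of bits is at most
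\[
r(\tau)Lv\,(Lh_\tau+\omega\sqrt L+1)\le h_\tau r(\tau)\Delta+4K\omega/\sqrt L\le h_\tau r(\tau)\Delta+b .
\]

Let $W$ be any BMS channel with $H(W)\le h_\tau$. Decode the diagonals $(u_{t+1-s,s})_{s\le L}$ for $t=1,\dots,r(\tau)L$ in turn. They involve only received groups. The symbols that precede $u_{t+1-s,s}$ in its group lie on earlier diagonals, so successive cancellation can decide it when $s$ is good for $W$. By (\ref{eq:count}), the diagonal has at least as many checks as there are weak indices. A Vandermonde system therefore gives the remaining symbols.

This completes the first $r(\tau)L-L+1$ groups, which include the first $r(\tau)-1$ rows. There are at most $r(\tau)\Delta$ decisions, each wrong with probability at most $\delta$ when made from correct earlier bits. Since $\omega\le\sqrt L$, a diagonal has $O(L)$ checks. Computing them and solving the system takes $L(\log L)^{O(1)}$ operations by fast polynomial arithmetic \cite{KL}.
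\end{proof}

\section{Finite Block Length Performance}
\label{sec:finite}

Theorem~\ref{thm:main} is optimal up to the factor $K^\alpha$. Fix a discrete BMS channel $W$ of positive dispersion, such as a binary symmetric channel with crossover probability in $(0,1/2)$. Any sequence of codes with $K$ information bits, length $n$ and error probability at most $2^{-E}$ satisfies
\[
nI(W)-K\ge c_W\sqrt{KE}
\]
for large $K$, where $c_W>0$. For fixed $E\ge2$ this follows from the normal approximation \cite{PPV}. For $E\to\infty$ with $E=o(K)$ it follows from the moderate deviations converse \cite{AW}. These bounds allow the code to depend on $W$ and place no limit on complexity. Wang and Duursma \cite{WD} attained this trade-off, in the exponents, with efficient codes for one known channel. Theorem~\ref{thm:main} attains it with one rateless code for a whole ordered class.

Theorem~\ref{thm:all} gives scaling exponent arbitrarily close to $5$. The bound $\mu+Q-1$ of \cite{Mondelli} grows with the number of channels. The staircase of \cite{HU} serves all BMS channels, but at one fixed rate. Its block length gives exponent $2\mu+1$, which exceeds $8$ because $\mu\ge3.579$ for Ar{\i}kan's kernel \cite{HAU}. The staircase in our proof is theirs. The improvement comes from Lemma~\ref{lem:kernel}, and ratelessness from Lemma~\ref{lem:cascade}.

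Our results are asymptotic. The kernel is very large when $\alpha$ is small, the decoding constant is exponential in its size, and we have not bounded the time needed to compute the tables of indices.

\section{Conclusion}
\label{sec:con}

Over an ordered class of symmetric channels, a rateless polar code with $O(n\log n)$ decoding can match the overhead of the best channel-specific code up to a factor $K^\alpha$. Bits that help short blocks are frozen only temporarily, and the same transmitted bits later serve a different purpose. Without an ordering, we have shown only that the best overhead exponent for quasi-linear decoding lies between $1/2$ and $4/5$. Determining it remains open.

\end{document}
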